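\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[T1]{fontenc}
\usepackage[colorlinks=true,linkcolor=blue]{hyperref}

\newtheorem{thm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{hyp}[equation]{Hypothesis}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}

\def\Z{\mathbb Z}\def\Q{\mathbb Q}\def\R{\mathbb R}\def\C{\mathbb C}
\def\A{\mathbb A}\def\F{\mathbb F}\def\cO{\mathcal O}\def\cD{\mathcal D}
\def\cA{\mathcal A}\def\cB{\mathcal B}\def\Qp{\overline{\Q}_p}
\def\GL{{\rm GL}}\def\Herm{{\rm Herm}}\def\Sel{{\rm Sel}}\def\Hom{{\rm Hom}}
\def\Fil{{\rm Fil}}\def\Frob{{\rm Frob}}\def\Dc{D_{\rm cris}}
\def\e{\mathbf e}\def\fu{\mathfrak u}\def\<{\langle}\def\>{\rangle}

\begin{document}

\title[Non-vanishing of twisted central values]{Non-vanishing of twisted central $L$-values for automorphic motives over CM-fields}
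\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Pi$ be a conjugate self-dual cuspidal automorphic representation of $\GL(n)$ over a CM-field, of regular weight, for which the center of the functional equation is a critical point. We prove that infinitely many twists of $\Pi$ by Hecke characters of finite order have a non-zero central $L$-value. There is no restriction on $n$, on the field or on the local components, no non-central critical point is needed, and finitely many representations can be treated simultaneously. For even $n$ this proves the non-vanishing conjecture of Grobner, Harris and Lin as they state it. The analogous result holds over totally real fields. The proof constructs a $p$-adic analogue of the Rallis tower out of overconvergent Siegel Eisenstein series. Its first occurrence turns a central zero into a Selmer class, and we show that all the Selmer groups involved can be killed by one twist.
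\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

This paper concerns the existence of non-vanishing twists of central $L$-values. Period relations are usually found by computing a twisted critical value in two ways, and the comparison says nothing if the value is zero. This is a real obstacle when the center is the only critical point. In their work on Deligne's conjecture, Grobner, Harris and Lin isolated the problem as a conjecture, \cite[Conj.\ 2.10]{GHL}. In \cite{GHL2} they avoid it, at the price of strong regularity assumptions.

Let $F$ be a CM-field with maximal totally real subfield $F^+$. We consider the following representations.

\begin{hyp}\label{H}
$\Pi\cong\Pi_0\otimes\chi_0$, where $\chi_0$ is a Hecke character of finite order, and $\Pi_0$ is a conjugate self-dual cuspidal automorphic representation of $\GL_n(\A_F)$ whose infinity type at each archimedean place is $\{z^{a_i}\bar z^{-a_i}\}_{1\le i\le n}$ with pairwise distinct $a_i\in\frac12+\Z$.
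\end{hyp}

For even $n$ the condition at infinity says that $\Pi_0$ is cohomological. For odd $n$ it says that $\Pi_0$ is a cohomological representation twisted in such a way that $s=\frac12$ becomes critical. Here is our main theorem.

\begin{thm}\label{main}
Let $\Pi_1,\dots,\Pi_J$ be representations of arbitrary degrees which satisfy Hyp.\ \ref{H}, and let $S$ be a finite set of finite places of $F^+$. There are infinitely many Hecke characters $\psi$ of $F^+$, of finite odd order and unramified at $S$, such that
$$L(\tfrac12,\Pi_j\otimes(\psi\circ N_{F/F^+}))\neq0\qquad\text{for all }1\le j\le J.$$
\end{thm}

\begin{cor}\label{corGHL}
Let $\Pi$ be a cohomological conjugate self-dual cuspidal automorphic representation of $\GL_n(\A_F)$. Let $\alpha_\infty=\prod_{v\mid\infty}z_v^{b_v}\bar z_v^{-b_v}$ with $b_v\in\frac n2+\Z$, and for finitely many finite places $v$ of $F$ let $\alpha_v$ be a continuous character of $\cO_{F,v}^\times$. There are infinitely many Hecke characters $\chi$ of $F$ with
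$$\chi_\infty=\alpha_\infty,\qquad \chi|_{\cO_{F,v}^\times}=\alpha_v,\qquad L(\tfrac12,\Pi\otimes\chi)\ne0.$$
\end{cor}

For even $n$ this contains Conj.\ 2.10 of \cite{GHL}, without the descent hypothesis made there. For odd $n$ it is that conjecture for the infinity types which make $s=\frac12$ critical. These are the infinity types to which it is applied in \cite{GHL}.

\begin{cor}\label{corTR}
Let $k$ be totally real and let $\pi_1,\dots,\pi_J$ be essentially self-dual cuspidal automorphic representations of general linear groups over $k$. Assume that the restriction to $\C^\times$ of each archimedean parameter is a sum of distinct characters $z^a\bar z^{-a}$, $a\in\frac12+\Z$. Then there are infinitely many Hecke characters $\psi$ of $k$ of finite order, unramified at any given finite set of places, such that $L(\frac12,\pi_j\otimes\psi)\ne0$ for all $j$.
\end{cor}

By \cite{NT}, this applies for instance to any finite collection of odd symmetric powers of non-CM Hilbert newforms of parallel weight two.\\

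Analytic methods give non-vanishing twists for $n=2$ over any number field \cite{Roh}, and for $n=3$ and $n=4$ over $\Q$ \cite{Luo,RY}. For unitary groups in at most four variables, Jiang and Zhang \cite{JZ} obtained them from Fourier coefficients. The known results in higher degree use $p$-adic $L$-functions, see \cite{DJR,Jan} and recently \cite{Liu}. They require a prime at which $\Pi$ is ordinary or nearly ordinary, whose existence is not known in general. They also start from a value already known to be non-zero, in practice a non-central critical value. Thm.\ \ref{main} needs neither.

\subsection*{About the proofs}
We show that a central zero produces a Selmer class, and that all such classes disappear after a suitable twist.

The first half belongs to the circle of ideas of Ribet \cite{Rib}, Skinner--Urban \cite{SU} and Bella\"iche--Chenevier \cite{BC}. The closest earlier result is that of Wan \cite{Wan}, who treats ordinary representations by means of Klingen Eisenstein families. The delicate point in that approach is to prove that the normalized Eisenstein series does not vanish together with its constant term. We do not prove this. Instead we restrict overconvergent Siegel Eisenstein series of one fixed weight from $U(t+m,t+m)$ to $U(t,t)\times U(m,m)$, for all $t\ge m$, and project the second variable to the form under study. This yields a $p$-adic analogue of the theta tower of Rallis \cite{Ral}. Its bottom step vanishes if the central value does. Some step is non-zero (Prop.\ \ref{stable}), because a large positive integer can be $p$-adically close to a negative one. The first non-zero step is then a cusp form with Eisenstein eigenvalues, and deforming it gives a Selmer class (Thm.\ \ref{criterion}).

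We have no bound for the first occurrence, so the class may lie in any one of infinitely many Tate twists. The second half of the proof kills all of them at once (Prop.\ \ref{kill}). Lowering Selmer ranks by twisting is an idea of Mazur and Rubin \cite{MR}. Our mechanism is a tame height pairing in the style of Mazur and Tate \cite{MT}.

Finally we need a totally split prime at which the Galois representations are irreducible. The primes of Patrikis--Taylor \cite{PT} need not split, and \cite{FW} excludes certain degrees, so we supply an argument in Prop.\ \ref{irred}. The device of completing $\Pi$ by characters to an isobaric sum with consecutive exponents is taken from \cite[\S5]{GHL}. It allows us to work with scalar weights throughout.

\subsection*{About the scope of the results}
The twists we produce are not conjugate self-dual. Conj.\ 2.10 of \cite{GHL} does not ask for this, and root numbers can forbid it, as for an elliptic curve and ring class characters under the Heegner hypothesis. The argument of \cite[\S5]{GHL} does use conjugate self-dual twists, however, and we do not prove that variant. Like \cite{GHL}, we use the endoscopic classification for unitary groups, here only in the quasi-split case \cite{Mok}.

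\numberwithin{equation}{section}
\section{Preliminaries}

\subsection{Number fields and characters}
We write $c$ for complex conjugation, $u$ for places of $F^+$, $v$ for places of $F$, and $\bar v=cv$. For a Hecke character $\chi$ of $F$ we put $\check\chi=(\chi^c)^{-1}$. The absolute Galois group of a field $k$ is $\Gamma_k$. Given a prime $p$, we identify $\Qp$ with $\C$ by an isomorphism $\iota$. Uniformizers correspond to geometric Frobenius elements. Thus the norm $\|\cdot\|$ corresponds to $\Q_p(1)$, which has Hodge number $-1$ and crystalline Frobenius $p^{-1}$.

\subsection{Galois representations}
If $\tau$ is an isobaric sum of representations $\Pi_0$ as in Hyp.\ \ref{H}, we let $\rho_\tau$ be the semisimple $p$-adic representation of $\Gamma_F$ whose Frobenius eigenvalues are the Satake parameters of $\tau\otimes\|\cdot\|^{1/2}$. It is pure of weight $-1$, satisfies $\rho_\tau^c\cong\rho_\tau^\vee(1)$, and is compatible with the local Langlands correspondence at all places, including those above $p$; cf.\ \cite[Thm.\ 2.1.1]{BLGGT} and \cite{Car}.

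\subsection{Unitary groups and holomorphic forms}
Let $H_N=U(N,N)$ be the quasi-split unitary group over $F^+$. Its Siegel parabolic $P_N$ consists of the elements $n(b)m(a)$, with $b\in\Herm_N$ and $m(a)={\rm diag}(a,a^{*-1})$. Put
$$J(\gamma,z)=\prod_{u\mid\infty}\det(c_\gamma z+d_\gamma)\det(\bar c_\gamma{}^tz+\bar d_\gamma).$$
A {\it classical form of weight $w$} is a function $f(z,g)$, holomorphic in the variable $z$ of the tube domain and smooth in $g\in H_N(\A_{F^+,f})$, with $f(\gamma z,\gamma g)=J(\gamma,z)^wf(z,g)$ for $\gamma\in H_N(F^+)$. Its Fourier coefficients are denoted $a(\beta,g)$, $\beta\in\Herm_N(F^+)$.

Until the end of \S\ref{sect:galois} we fix the following data.

\begin{hyp}\label{standing}
\begin{enumerate}
\item[(a)] $F^+\ne\Q$, and $\tau$ is an isobaric sum of conjugate self-dual cuspidal representations, of total degree $2m$, with exponents $\pm\frac12,\dots,\pm(m-\frac12)$ at each archimedean place. Moreover $\tau^\vee$ is the base change of a cuspidal representation $\pi$ of $H_m$ generated by a classical form of weight $m$.
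\item[(b)] $\chi$ is a Hecke character of $F$ of finite order, and $\omega=\chi|_{\A_{F^+}^\times}$.
\item[(c)] $S$ is a non-empty finite set of finite places of $F^+$, outside which $F/\Q$, $\pi$ and $\chi$ are unramified. The ring $\cO_{F,S}$ of $S$-integers is principal, and $\omega_u^2\ne1$ for all $u\in S$.
\item[(d)] $p$ is an odd prime, prime to $S$ and totally split in $F$, and $\chi_v=1$ for all $v\mid p$.
\end{enumerate}
\end{hyp}

We put $H_{N,S}=\prod_{u\in S}H_N(F^+_u)$ and use the subscript $S$ similarly elsewhere. All forms are spherical outside $Sp$, and the level $K_S\subset H_{N,S}$ is neat and allowed to shrink. At $p$, classical forms are spherical or have Siegel parahoric level $K_0(p)$. For $v\mid p$ above $u$, let $p_v$ be the id\`ele with component $p$ at $v$ and $1$ elsewhere. In weight $w$ we put
$$U_v=p^{Nw}\int_{\Herm_N(\cO_u)}n(b)\,m(p_v)\,db,\qquad U=\prod_{v\mid p}U_v,$$
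the group acting by right translation. The {\it boundary values} of a form are the images of its $H_{N,S}$-translates under the Siegel operator. They are forms on $H_{N-1}$.

\subsection{Interlude: A brief review of overconvergent forms}
Let $X_N$ be the minimal compactification of the Shimura variety of $H_N$ of level $K_S$, spherical at $p$. It is a union of components of a compactified PEL variety with dense ordinary locus. Forms of weight $w$ are sections of the $w$-th power of the determinant of the Hodge bundle. Let $A$ be a lift of a $p$-power of the Hasse invariant, of weight $w_A$. For small rational $\varrho>0$ let $X_N(\varrho)$ be the affinoid $\{|A|\ge p^{-\varrho}\}$. Let $M_w(\varrho)$ be the Banach space of sections of weight $w\in\Z$ on it, over a finite extension of $\Q_p$. The union over $\varrho$, $K_S$ and the finite extensions is the space $M^\dagger_w(H_N)$ of overconvergent forms. Since $\cO_{F,S}$ is principal, such a form vanishes on the boundary if and only if all its boundary values are zero. It is then called {\it cuspidal}.

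We use the following standard facts, cf.\ \cite{Col,KL,Bra}.

\begin{enumerate}
\item[(O1)] Classical forms of level $K_0(p)$ embed in $M_w(\varrho)$ by means of the canonical subgroup. The operators $U_v$, the Hecke operators away from $p$, products, boundary values and restriction from $H_{t+m}$ to $H_t\times H_m$ extend continuously to overconvergent forms. The operator $U$ maps $M_w(\varrho)$ to $M_w(\varrho')$ for some $\varrho'>\varrho$, and the restriction $M_w(\varrho')\to M_w(\varrho)$ is compact. The quotients $h/A^j$, with $h$ a classical cusp form spherical at $p$, are dense in the cuspidal subspace.
\item[(O2)] The coefficients $a(\beta,m(a))$, $a\in\GL_N(F_S)$, are continuous and determine an overconvergent form. (Every component of $X_N(\varrho)$ contains one of the cusps $m(a)$.)
\item[(O3)] If $T$ is one of the Hecke operators in (O1), then $j\mapsto A^{-j}TA^j$ extends to an analytic family of operators on a $p$-adic disc around $j=0$.
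\item[(O4)] A cuspidal overconvergent eigenform of the $U_v$, whose weight is large enough in terms of its slopes, is a classical cusp form of level $K_0(p)$; see \cite{BPS} and \cite[\S5.12]{BP}.
\end{enumerate}

For integers, $w'\to w$ will mean convergence in $\Z/(p-1)\times\Z_p$. If $g_{w'}$ has weight $w'=w+jw_A$, we write $g_{w'}\to g$ when $A^{-j}g_{w'}\to g$ in some $M_w(\varrho)$. Two lifts of the Hasse invariant have a ratio close to $1$, so this notion does not depend on $A$. It is compatible with all the operations in (O1).

\begin{lem}\label{conv}
Let $w'\to w$, and let $g_{w'}$ be $U$-invariant overconvergent forms of a fixed level, defined over a fixed finite extension of $\Q_p$. If each coefficient $a(\beta,m(a))$ of $g_{w'}$ converges, then $g_{w'}$ converges to a $U$-invariant overconvergent form of weight $w$.
\end{lem}
\begin{proof}
Put $x_j=A^{-j}g_{w'}$. By $U$-invariance these lie in one space $M_w(\varrho)$. Their coefficients have the same limits as those of $g_{w'}$, since $A\equiv1\bmod p$ on $q$-expansions. By (O1) and (O3), a bounded sequence of vectors fixed by the operators $A^{-j}UA^j$ is bounded in $M_w(\varrho')$, hence relatively compact in $M_w(\varrho)$. If $(x_j)$ were unbounded, a rescaled subsequence would therefore converge to a non-zero form with vanishing coefficients, contradicting (O2). So $(x_j)$ is relatively compact, and by (O2) it has only one limit point.
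\end{proof}

\begin{lem}\label{approx}
Let $g$ be a cuspidal overconvergent form of weight $w$. Assume that it is an eigenform for the $U_v$, with non-zero eigenvalues, and for the spherical Hecke operators at the split places outside $Sp$. Then there are classical cuspidal eigenforms $g_i$ of fixed level and of weights $w_i$, with $w_i\to w$ and $w_i\to+\infty$ in $\R$, whose eigenvalues lie in one finite extension of $\Q_p$ and converge to those of $g$.
\end{lem}
\begin{proof}
By (O3) and Riesz theory \cite{Col}, over a small disc in the variable $j$ the cusp forms of $U$-slope at most that of $g$ form a finite free module. The Hecke algebra of this module is finite and flat over the disc. So the point defined by $g$ is a limit of points of bounded degree above the integers $j=p^i$. Now apply (O4).
\end{proof}

\subsection{Refinements, Selmer groups, and a criterion for non-vanishing}
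For $v\mid p$ the representation $\rho_\tau|_{\Gamma_{F_v}}$ is crystalline, with Hodge numbers $-m,\dots,m-1$.

\begin{defn}\label{refinement}
A {\it good refinement} of $\tau$ is a family of $\varphi$-stable subspaces $D_v^+\subset\Dc(\rho_\tau|_{\Gamma_{F_v}})$, $v\mid p$, such that
\begin{enumerate}
\item[(i)] $D_v^+$ is a complement of $\Fil^0$;
\item[(ii)] $\det(\varphi|D_v^+)$ is a simple root of the characteristic polynomial of $\Lambda^m\varphi$;
\item[(iii)] $D_{\bar v}^+$ is the annihilator of $D_v^+$ under $\rho_\tau^c\cong\rho_\tau^\vee(1)$.
\end{enumerate}
We put $\fu_v=p^{m(m+1)/2}\det(\varphi|D_v^+)$.
\end{defn}

By (ii), $D_v^+$ is stable under all automorphisms commuting with $\varphi$. It is therefore the direct sum of subspaces $D_v^+(B)$, where $B$ runs over the irreducible constituents of $\rho_\tau$. Write $\cD(\cdot)$ for $(\varphi,\Gamma)$-modules over the Robba ring, and $\cD_v^+(B)\subset\cD(B|_{\Gamma_{F_v}})$ for the saturated submodule defined by $D_v^+(B)$. We consider the representations
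\begin{equation}\label{Vs}
V=B\otimes\check\chi(i)\quad(i\ge0)\qquad\text{and}\qquad V=\chi^{-1}\check\chi(i)\quad(i\ge1).
\end{equation}
We put $\cD^+_v(V)=\cD^+_v(B)(i)$ in the first case and $\cD_v^+(V)=0$ in the second. Let $\Sel(V)\subset H^1(F,V)$ consist of the classes which are unramified outside $Sp$ and lie in the image of $H^1(\cD_v^+(V))$ at each $v\mid p$. In the first case the Frobenius eigenvalues have odd weight, so $H^0$ and $H^2$ of $\cD_v^+(V)$ vanish. The Euler characteristic formula gives
\begin{equation}\label{locdim}
\dim H^1(\cD_v^+(V))=\dim D_v^+(B).
\end{equation}
The next three sections prove the following criterion.

\begin{thm}\label{criterion}
Assume Hyp.\ \ref{standing} and let a good refinement of $\tau$ be given. If $\Sel(V)=0$ for all $V$ in \eqref{Vs}, then $L(\frac12,\tau\otimes\chi)\ne0$.
\end{thm}

\section{Overconvergent Siegel Eisenstein series}

The $q$-expansions in this section are of the kind familiar from the Eisenstein measures of \cite{HLS}. We need to know that they are overconvergent, and to control their boundary values.

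\subsection{Local sections}
For a finite place $u$ and $w\in\Z$, let $I_{N,u}(\chi,w)$ be the space of smooth functions on $H_N(F_u^+)$ with
$$f(n(b)m(a)g)=\chi(\det a)\|\det a\|^wf(g).$$
The center of the functional equation is $w=N/2$. For non-singular $\beta$, let $W_\beta$ be the Jacquet integral of index $\beta$. It satisfies
\begin{equation}\label{levi}
W_\beta(m(a)f)=\check\chi(\det a)\|\det a\|^{N-w}\,W_{a^*\beta a}(f).
\end{equation}

{\it Places in $S$.} Since $\omega_u^2\ne1$, the representation $I_{N,w}=\bigotimes_{u\in S}I_{N,u}(\chi,w)$ is irreducible for every $w\in\Z$; see \cite{KS}, and the Bernstein--Zelevinsky criterion at split places. By a {\it test function} we mean a Schwartz function $\Phi$ on $\Herm_N(F_S^+)$ which is supported on non-singular matrices. We let $f_\Phi\in I_{N,w}$ be the section supported in the big cell with $W_\beta(f_\Phi)=\Phi(\beta)$.

{\it Places outside $Sp$.} Let $f_u^0$ be the spherical section. Then $W_\beta(f^0_u)$ vanishes unless $\beta$ is integral, in which case
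$$W_\beta(f_u^0)=\mathcal F_u(\beta;\omega(\varpi_u)q_u^{-2w})\prod_{j=0}^{N-1}L_u(2w-j,\omega\varepsilon_{F/F^+}^j)^{-1}.$$
Here $\mathcal F_u(\beta;X)\in\Z[X]$ is the Siegel series. It depends only on the $\GL_N(\cO_{F,u})$-class of $\beta$ and equals $1$ if $\beta$ is unimodular, cf.\ \cite[\S13]{Shi}. For even $t$ one has
\begin{equation}\label{siegel}
\mathcal F_u(1_t\oplus\gamma;X)=\mathcal F_u(\gamma;q_u^tX).
\end{equation}
Indeed, for $X=q_u^{-2w}$ with $w$ large these are normalized representation densities by the unimodular lattice of rank $2w$, in which the complement of $1_t$ is unimodular of rank $2w-t$.

{\it Places above $p$.} Let $w>N$ or $w=N/2$. Then $I_{N,u}(1,w)$ is an irreducible representation of $\GL_{2N}(\Q_p)$, isomorphic to $I_{N,u}(1,N-w)$. The functionals $W_\beta$ are unique up to scalars, and the non-singular $\beta$ form one orbit. So by \eqref{levi} we may normalize the isomorphism to carry $|\det\beta|_u^{N-2w}W_\beta$ to $W_\beta$ for all $\beta$. Transporting a section supported in the big cell, we obtain a $K_0(p)$-invariant vector $f_u^{\rm ord}\in I_{N,u}(1,w)$ with
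$$|\det\beta|_u^{N-2w}\,W_\beta(f_u^{\rm ord})=\mathbf 1_{\Herm_N(\cO_u)}(\beta).$$
On such transported sections, described by a function $\Phi(\beta)$, the element $m(a)$ acts by
\begin{equation}\label{pmodel}
\Phi(\beta)\longmapsto\|\det a\|^w\,\Phi(a^*\beta a).
\end{equation}
Hence $U_vf_u^{\rm ord}=f_u^{\rm ord}$.

Let $w>N$. By the geometric lemma, the eigenvalues of $U_v$ on the $K_0(p)$-invariants are $p^{j(2w-2N+j)}$, $0\le j\le N$, so the eigenvalue $1$ is simple. Evaluation at the identity is a $U_v$-invariant functional, whence $f_u^{\rm ord}(1)\ne0$. Restriction to $H_{N-1}$ commutes with $U_v$. It therefore sends $f_u^{\rm ord}$ to a non-zero multiple of the corresponding vector for $H_{N-1}$.

\subsection{The Eisenstein series}
For $w>N$ and $f\in I_{N,w}$, put $\tilde f=f\otimes\bigotimes_{u\mid p} f_u^{\rm ord}\otimes\bigotimes_{u\nmid Sp} f_u^0$. The series
$$\sum_{\gamma\in P_N(F^+)\backslash H_N(F^+)}\tilde f(\gamma g)J(\gamma,z)^{-w}$$
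converges absolutely. By \cite[\S18]{Shi}, a constant multiple $E_{N,w}(f)$ of it, with a non-zero constant independent of $f$, has the following property. For $f=f_\Phi$ and $a\in\GL_N(F_S)$, the coefficient $a(\beta,m(a))$ vanishes unless $\beta$ is totally positive definite and integral outside $S$, and then it equals
\begin{equation}\label{coeff}
\check\chi(\det a)\|\det a\|^{N-w}\,\Phi(a^*\beta a)\,\<\det\beta\>^{2w-N}\prod_{u\nmid Sp}\mathcal F_u(\beta;\omega(\varpi_u)q_u^{-2w}).
\end{equation}
Here $\<x\>$ is the prime-to-$p$ part of $N_{F^+/\Q}(x)$. The expression \eqref{coeff} makes sense for all $w\in\Z$ and is $p$-adically continuous in $w$.

We identify the spaces $I_{N,w}$ for varying $w$ by restriction to a good maximal compact subgroup of $H_{N,S}$.

\begin{prop}\label{eis}
For all $N\ge1$ and $w\in\Z$ there is an injective $H_{N,S}$-equivariant map $E_{N,w}:I_{N,w}\to M_w^\dagger(H_N)$, equal to the one above if $w>N$, with the following properties.
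\begin{enumerate}
\item[(a)] The coefficients of $E_{N,w}(f_\Phi)$ are given by \eqref{coeff}.
\item[(b)] $E_{N,w'}(f)\to E_{N,w}(f)$ as $w'\to w$.
\item[(c)] For $N\ge2$, the boundary values of $E_{N,w}(f)$ lie in the image of $E_{N-1,w}$.
\item[(d)] For $N=2m$, the form $E_{2m,m}(f)$ is classical. Up to a constant it is the value at the center of the complex Siegel Eisenstein series attached to $\tilde f$.
\end{enumerate}
\end{prop}
\begin{proof}
Let $w'\to w$ with $w'>N$. By Lem.\ \ref{conv}, $E_{N,w'}(f_\Phi)$ converges to a form with coefficients \eqref{coeff}. Fix $K_S$. Since $I_{N,w}$ is irreducible, there are test functions $\Phi_i$ and Hecke operators $T_i$ at $S$ such that the $T_if_{\Phi_i}$ are a basis of $I_{N,w}^{K_S}$. The corresponding vectors in weight $w'$ are Laurent polynomials in the $q_u^{w'}$, $u\in S$. So they remain a basis for $w'$ near $w$, and
$$E_{N,w'}(f)=\sum_i x_i(w')\,T_iE_{N,w'}(f_{\Phi_i})$$
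with continuous coefficients $x_i$. Thus $E_{N,w'}(f)$ converges, and we define $E_{N,w}(f)$ as the limit. The resulting map is equivariant and satisfies (a). It is non-zero, as one sees from $\beta=1_N$, hence injective. Repeating the argument without the restriction $w'>N$ gives (b).

For $w'>N$, the Siegel operator sends an Eisenstein series to the Eisenstein series of the restricted section. So a boundary value of $E_{N,w'}(f)$ is a linear combination of the forms $E_{N-1,w'}(f_i)$, where the $f_i$ are a fixed basis of the invariants of a fixed open compact subgroup. These forms have linearly independent limits, and (c) follows.

For (d), recall that the complex Eisenstein series has no pole at the center, and that its value there depends equivariantly on $f$. So we may take $f=f_\Phi$. Then only the big cell contributes to the coefficients at $m(a)$, and only non-singular $\beta$ occur. At the center, the archimedean integral vanishes unless $\beta$ is totally positive, and is then given by the same formula as in the convergent range, \cite[\S18]{Shi}. The values $L(2m-j,\omega\varepsilon_{F/F^+}^j)$, $0\le j<2m$, are finite and non-zero, since $\omega^2\ne1$. Hence the value at the center is a holomorphic form with coefficients proportional to \eqref{coeff}, and (O2) gives (d).
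\end{proof}

\section{A $p$-adic tower and its first occurrence}

\subsection{Definition of the tower}
Fix a good refinement. Consider the subspace of $M_m^\dagger(H_m)$ on which the spherical Hecke algebra outside $Sp$ has the generalized eigenvalues of $\pi$, and each $U_{\bar v}$ has generalized eigenvalue $\fu_v$. Since $U$ is compact, this subspace is finite-dimensional at each level. The projector $\e$ onto it is continuous and commutes with $H_{m,S}$.

The image of $\e$ contains a non-zero cusp form. Indeed, $(\tau^\vee)_{\bar v}\cong\tau_v$ is an irreducible principal series. On its $K_0(p)$-invariants, $U_{\bar v}$ has as eigenvalues $p^{m^2/2}$ times the products of $m$ Satake parameters. The choice corresponding to $D_v^+$ gives $\fu_v$, and by Def.\ \ref{refinement}.(iii) the eigenvalue of $U_v$ on the same vector is $\fu_{\bar v}$.

For $t=m+r$ with $r\ge0$, and $f\in I_{t+m,m}$, we put
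$$Z_t(f)=E_{t+m,m}(f)|_{H_t\times H_m},\qquad \Theta_t(f)=(1\otimes\e)Z_t(f).$$
Thus $\Theta_t(f)$ is a finite sum of products of a form in $M^\dagger_m(H_t)$ and a form in the image of $\e$.

\begin{lem}\label{hecke}
{\rm(a)} $(U_v\otimes1)Z_t(f)=(1\otimes U_{\bar v})Z_t(f)$ for all $v\mid p$.

{\rm(b)} Let $u\nmid Sp$ be split. There is a homomorphism $T\mapsto T'$ from the spherical Hecke algebra of $H_t(F^+_u)$ to that of $H_m(F_u^+)$ with $(T\otimes1)Z_t(f)=(1\otimes T')Z_t(f)$. It carries the parameter $\tau^\vee$ to
\begin{equation}\label{param}
(\tau\otimes\chi\check\chi)\ \boxplus\ \mathop{\boxplus}_{j=1}^r\big(\chi\|\cdot\|^{\frac12-j}\boxplus\check\chi\|\cdot\|^{j-\frac12}\big).
\end{equation}
\end{lem}
\begin{proof}
By Prop.\ \ref{eis}.(b) it suffices to prove identities between local sections in weights $w>t+m$, and to let $w\to m$.

(a) Identify $\Herm_{t+m}(F_u^+)$ with a space of matrices $\beta=\left(\begin{smallmatrix}\beta_{11}&\beta_{12}\\\beta_{21}&\beta_{22}\end{smallmatrix}\right)$ over $\Q_p$ by means of $v$. By \eqref{pmodel}, both operators send $f_u^{\rm ord}$ to the section described by the characteristic function of the set where $\beta_{11}$, $\beta_{12}$, $p\beta_{21}$ and $\beta_{22}$ are integral.

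(b) A section is determined by its restriction to the open orbit of $H_t\times H_m$. As in the pullback formula \cite[\S22]{Shi}, this embeds $I_{t+m,u}(\chi,w)$ in the representation induced, without normalization, from the representation $\chi\|\det\|^w\otimes C^\infty(H_m)$ of the parabolic subgroup of $H_t$ with Levi factor $\GL_r\times H_m$. The two copies of $H_m$ act on $C^\infty(H_m)$ by left and right translation, one of them twisted by $\chi\circ\det$. So the Bernstein center of $H_t$ acts through that of $H_m$. The map on parameters is \eqref{param}, with $\chi$ replaced by $\chi\|\cdot\|^{w-m}$. It is continuous in $w$.
\end{proof}

\subsection{The bottom of the tower}

\begin{lem}\label{bottom}
If $L(\frac12,\tau\otimes\chi)=0$, then $\Theta_m=0$.
\end{lem}
\begin{proof}
By Prop.\ \ref{eis}.(d), $Z_m(f)$ is classical. Consider the generalized eigenspace of the spherical Hecke algebra, for the eigenvalues of $\pi$, in the classical forms of weight $m$ on $H_m$. It consists of cusp forms. For a non-zero constant term would put a unitary character times $\|\cdot\|^{1/2}$ into the parameter, whereas $\tau$ is tempered. The other generalized eigenspaces are orthogonal to this one.

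It is therefore enough to show that $Z_m(f)$ is orthogonal, in the second variable, to every cuspidal $\pi'$ with base change $\tau^\vee$. By the doubling method \cite{Yam}, the pairing with a form in $\pi'$ is a cusp form in the first variable. Its inner products with cusp forms are finite sums of values at $s=0$ of
$$\frac{L^{\Sigma}(s+\frac12,\tau\otimes\chi)}{\prod_{j=1}^{2m}L^{\Sigma}(2s+j,\omega\varepsilon_{F/F^+}^j)}\prod_{u\in\Sigma}\mathcal Z_u(s),$$
where $\Sigma$ consists of $S$ and the places above $p\infty$. Since $\pi'$ is tempered, by \cite{Mok,Car}, the local integrals $\mathcal Z_u(s)$ converge near $s=0$, and the local $L$-factors have no pole at $\frac12$. The denominator does not vanish at $s=0$. So the expression vanishes there.
\end{proof}

\subsection{The tower is not zero}
For even $t$ and a Schwartz function $\phi$ on $M_{t\times m}(F_S)$, let $\theta_\phi$ be the theta series on $H_m$ attached to the standard definite hermitian space $F^t$, the trivial splitting character, and the standard lattice outside $S$. It has weight $t/2$, and
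$$\theta_\phi(z,m(a))=\|\det a\|^{t/2}\sum_{x\in M_{t\times m}(\cO_{F,S})}\phi(xa)\,e^{2\pi i\,{\rm tr}(x^*xz)}.$$
The next lemma is the usual solution of the basis problem.

\begin{lem}\label{basis}
If $t$ is even and large enough, every classical cusp form of weight $t/2$ on $H_m$ which is spherical outside $S$ is of the form $\theta_\phi$.
\end{lem}
\begin{proof}
We may assume that the form $h$ generates an irreducible representation. By the pullback formula \cite[\S22]{Shi}, a non-zero multiple of $h$ is obtained by pairing a cusp form with the restriction to $H_m\times H_m$ of a Siegel Eisenstein series on $H_{2m}$. This series has weight $t/2$ and trivial character, and is spherical outside $S$. The multiple is non-zero because the Euler product which occurs converges absolutely.

For $t>4m$ the representations $I_{2m,u}(1,t/2)$ are irreducible, so all their sections are Siegel--Weil sections. By the Siegel--Weil formula \cite{Weil}, the restricted Eisenstein series is a finite sum of products of theta series of $F^t$, translated by elements of the finite adelic unitary group of $F^t$. By strong approximation and Hyp.\ \ref{standing}.(c), these elements can be taken to be supported at $S$.
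\end{proof}

\begin{lem}\label{unit}
Let $w_0>m$. For $K_S$ small enough there are $g_i\in E_{m,w_0}(I_{m,w_0})$ and $b_i\in M_{-w_0}(\varrho)$, finite in number, with $\sum g_ib_i=1$.
\end{lem}
\begin{proof}
We first show that the forms $E_{m,w_0}(f)$ have no common zero in the tower of the $X_m(\varrho)$. Let $(z,g)$ be an interior point. By weak approximation there is $\gamma_0\in H_m(F^+)$ such that the part of $\tilde f(\gamma_0g)$ outside $S$ is non-zero. Let the support of $f$ shrink to the image of $\gamma_0g$ in the flag variety at $S$. By dominated convergence, the Eisenstein series at $(z,g)$ tends to its term of index $\gamma_0$, which is non-zero. At a boundary point we apply the same argument to the boundary values, using that $f_u^{\rm ord}$ has non-zero restrictions.

The common zero sets at deeper and deeper normal levels descend to a decreasing family of closed analytic subsets of one affinoid, with empty intersection. So one of them is empty, and the Nullstellensatz applies.
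\end{proof}

\begin{prop}\label{stable}
There is a $t\ge m$ with $\Theta_t\ne0$.
\end{prop}
\begin{proof}
Suppose that $\Theta_t=0$ for all $t$. We proceed in two steps.

{\bf A.} Let $t$ be even and large. Given $\phi$, and a test function $\Phi'$ of size $m$, choose a test function $\Phi$ of size $t+m$ such that
$$\Phi(\beta)=\phi(x)\Phi'(\gamma)\qquad\text{for }\beta=\begin{pmatrix}1_t&x\\x^*&\gamma+x^*x\end{pmatrix}.$$
Here $\det\beta=\det\gamma$, and $\beta$ is positive if and only if $\gamma$ is. At a place outside $S$, $\beta$ is integral if and only if $x$ and $\gamma$ are, and then $\beta$ is equivalent to $1_t\oplus\gamma$. Take the Fourier coefficient $a(1_t,1)$ of $Z_t(f_\Phi)$ in the first variable. By \eqref{coeff}, \eqref{siegel} and (O2), the resulting form on $H_m$ is
$$E_{m,m-t/2}(f_{\Phi'})\cdot\theta_\phi.$$
So $\e$ kills this product. Now $\e$ commutes with $H_{m,S}$, the space of the $\theta_\phi$ is stable under $H_{m,S}$, and the translates of the $f_{\Phi'}$ span $I_{m,m-t/2}$. With Lem.\ \ref{basis} we conclude that
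\begin{equation}\label{killed}
\e\big(E_{m,m-t/2}(f)\cdot h\big)=0
\end{equation}
for all $f$ and all classical cusp forms $h$ of weight $t/2$ which are spherical outside $S$.

{\bf B.} Let $g_0$ be a non-zero cusp form in the image of $\e$, and let $w_0>m$. By Lem.\ \ref{unit}, $g_0=\sum g_i\cdot(b_ig_0)$. So there are $f\in I_{m,w_0}$ and a cuspidal $h\in M_{m-w_0}(\varrho)$ with
$$\e(E_{m,w_0}(f)\cdot h)\ne0.$$
By (O1) and the continuity of $\e$, we may assume that $hA^{j}$ is a classical cusp form, spherical at $p$, for all large $j$. Take $j=p^i$ and define $t$ by $t/2=m-w_0+jw_A$. Then \eqref{killed} says that $\e$ kills
$$\big(A^jE_{m,w_0-jw_A}(f)\big)\cdot h.$$
By Prop.\ \ref{eis}.(b) this form converges to $E_{m,w_0}(f)\cdot h$ as $i\to\infty$. This is a contradiction.
\end{proof}

\subsection{First occurrence}

\begin{thm}\label{first}
Suppose that $L(\frac12,\tau\otimes\chi)=0$. Then for some $r\ge1$ there is a non-zero cuspidal overconvergent form of weight $m$ on $H_{m+r}$, which has $U_v$-eigenvalue $\fu_v$ for all $v\mid p$, and has the parameter \eqref{param} at all split places outside $Sp$.
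\end{thm}
\begin{proof}
Let $t\ge m$ be minimal with $\Theta_t\ne0$. It exists by Prop.\ \ref{stable}, and $t>m$ by Lem.\ \ref{bottom}. Choose $f$ with $\Theta_t(f)\neq0$. Boundary values in the first variable commute with restriction and with $\e$. By Prop.\ \ref{eis}.(c), those of $\Theta_t(f)$ lie in the image of $\Theta_{t-1}=0$. So the first components of $\Theta_t(f)$ span a non-zero finite-dimensional space of cusp forms. By Lem.\ \ref{hecke} this space is stable under the Hecke operators in question and has the stated generalized eigenvalues. It therefore contains an eigenform.
\end{proof}

\section{Proof of the criterion}\label{sect:galois}

We now prove Thm.\ \ref{criterion}. Suppose that $L(\frac12,\tau\otimes\chi)=0$, and let $t=m+r$ be as in Thm.\ \ref{first}. The Galois representation attached to \eqref{param} is
$$R_0=(\rho_\tau\otimes\chi\check\chi)\oplus\bigoplus_{j=1}^r\big(\chi(1-j)\oplus\check\chi(j)\big).$$
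Let $\cA=\{\chi(1-j)\}_{1\le j\le r}$, and let $\cB$ be the set of the other constituents. The members of $\cA$ have weights $\ge0$ and those of $\cB$ have weights $<0$. We extend the notation $D_v^+(\cdot)$ by taking all of $\Dc$ for $\chi(1-j)$, and zero for $\check\chi(j)$. Then $D^+_v(R_0)$ has dimension $t$ and Hodge numbers $-m,\dots,r-1$. Their sum is $h=-tm+t(t-1)/2$, and $\det(\varphi|D_v^+(R_0))=\fu_vp^h$. A product of $t$ eigenvalues of $\varphi$ with this complex absolute value must involve all of $\cA$ and no $\check\chi(j)$. So Def.\ \ref{refinement}.(ii) shows that
\begin{equation}\label{simple}
\fu_vp^h\text{ is a simple eigenvalue of $\varphi$ on }\Dc(\Lambda^tR_0).
\end{equation}

\subsubsection*{Step 1: Classical points.}
Apply Lem.\ \ref{approx} to the form of Thm.\ \ref{first}. By \cite{Mok} and \cite{BLGGT,Car}, the base change of $g_i$, twisted by $\|\cdot\|^{1/2}$, has a semisimple Galois representation $R_i$ of dimension $2t$, unramified outside $Sp$. At $v\mid p$ it is semistable, with Hodge numbers
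$$-w_i,\dots,-w_i+t-1,\quad w_i-t,\dots,w_i-1.$$
Let $h_i=-tw_i+t(t-1)/2$ be the sum of the first $t$ of them. If $\fu_{v,i}$ is the $U_v$-eigenvalue of $g_i$, then by local-global compatibility $\fu_{v,i}p^{h_i}$ is a product of $t$ eigenvalues of $\varphi$.

The valuation of $\fu_{v,i}$ is bounded, and the Newton polygon lies above the Hodge polygon. So these $t$ eigenvalues have slopes $-w_i+O(1)$, and the others have slopes $w_i+O(1)$. For large $i$ the former span a subspace $D_{v,i}^+\subset D_{\rm st}(R_i)$ stable under $\varphi$ and monodromy. All Hodge numbers of $\Lambda^tR_i$ are at least $h_i$, and therefore
\begin{equation}\label{period}
0\ne\Lambda^tD^+_{v,i}\subset\Fil^{h_i}\Dc(\Lambda^tR_i)^{\varphi=\fu_{v,i}p^{h_i}}.
\end{equation}

\subsubsection*{Step 2: A limit of lattices.}
All the $R_i$ can be defined over one finite extension of $\Q_p$, with ring of integers $\cO$. Let $\gamma$ be a Frobenius element at a split place outside $Sp$. Its characteristic polynomial on $R_0$ is a product $P_\cA P_\cB$, and the factors are coprime because the weights differ. For large $i$, its characteristic polynomial on $R_i$ has a factor $P_{\cA,i}$ converging to $P_\cA$. Choose a basis $x_{i,1},\dots,x_{i,r}$ of $\ker P_{\cA,i}(\gamma)$. Let $L_i$ be the $\cO[\Gamma_F]$-module it generates and $W_i=L_i[1/p]$. Write $R_i=W_i\oplus W_i'$ and choose a stable lattice in $W'_i$.

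The set of continuous homomorphisms $\Gamma_F\to\GL_d(\cO)$ unramified outside $Sp$ is compact. After choosing bases of the lattices and passing to a subsequence, we may assume that $W_i\to W$, $W_i'\to W'$, and that the vectors $x_{i,j}$ converge. By Chebotarev's theorem, $R=W\oplus W'$ has semisimplification $R_0$. The limits of the $x_{i,j}$ are killed by $P_\cA(\gamma)$, and by Nakayama's lemma they generate $W$. Hence
\begin{equation}\label{noquot}
\text{no member of $\cB$ is a quotient of $W$.}
\end{equation}

We may also assume that $a_v=\dim(D^+_{v,i}\cap D_{\rm st}(W_i))$ does not depend on $i$. The period \eqref{period} then belongs to $\Lambda^{a_v}W_i\otimes\Lambda^{t-a_v}W'_i$. For a representation $Y$ of $\Gamma_{\Q_p}$ and $x\ne0$, the space $\Fil^0\Dc(Y)^{\varphi=x}$ is $H^0$ of an unramified twist of $\cD(Y)$, \cite[\S2.4]{BC}. Its non-vanishing is a closed condition on $(Y,x)$, by \cite[Thm.\ 4.4.5]{KPX} applied over a framed deformation space. Twisting by the $h_i$-th power of the cyclotomic character and passing to the limit, we obtain
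\begin{equation}\label{limitperiod}
\Fil^h\Dc(\Lambda^{a_v}W\otimes\Lambda^{t-a_v}W')^{\varphi=\fu_vp^h}\ne0.
\end{equation}

\subsubsection*{Step 3: $\dim W>r$.}
Otherwise the constituents of $W$ are exactly the members of $\cA$. By \eqref{simple} and \eqref{limitperiod}, $a_v=r$ for every $v\mid p$. So the de Rham character $\det W_i$ has Hodge number $-rw_i+O(1)$ at every embedding of $F$. It is therefore pure of weight $-2rw_i+O(1)$. But $g_i$ is a cusp form, so its local components are unitary, and its Satake parameters at a fixed split place are bounded above and below independently of $i$. This is a contradiction for large $i$.

\subsubsection*{Step 4: The Selmer class.}
By Step 3, $W$ has a constituent in $\cB$. It follows that $W$ has a non-split subquotient
$$0\to B'\to Y\to A'\to0,\qquad B'\in\cB,\ A'\in\cA.$$
For otherwise we could move a constituent in $\cB$ to the top of a composition series, contradicting \eqref{noquot}. The representation $V=B'\otimes A'^{-1}$ occurs in \eqref{Vs}, and $[Y]\in H^1(F,V)$ is non-zero and unramified outside $Sp$. It remains to check the condition at $v\mid p$.

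Put $a=\dim D_v^+(B')$. Filter $R$ so that one graded piece is $Y$ and the others are irreducible. By left exactness, \eqref{limitperiod} gives a non-zero period $y$, with the same eigenvalue and in $\Fil^h$, in a graded piece of $\Lambda^tR$. By \eqref{simple} this piece is $\Lambda^{a+1}Y\otimes Y'$, where $Y'$ is the tensor product of the $\Lambda^{\dim D_v^+(C)}C$ over the remaining constituents $C$. As $Y'$ is crystalline, \eqref{simple} also shows that $y=y_1\otimes y_2$, where $y_2$ spans $\bigotimes_C\det D_v^+(C)$. The filtration degree of $y_2$ is exactly the sum of the Hodge numbers of the $D_v^+(C)$. So the degree of $y_1$ is at least the sum of those of $D_v^+(B')$ and $A'$. In other words, $y_1$ defines a non-zero map
$$\delta:=\det\cD_v^+(B')\otimes\cD(A')\longrightarrow\Lambda^{a+1}\cD(Y).$$
Consider the exact sequence $0\to\Lambda^{a+1}B'\to\Lambda^{a+1}Y\to\Lambda^aB'\otimes A'\to0$. By \eqref{simple}, our map lifts a non-zero multiple of the inclusion of $\delta$ in $\cD(\Lambda^aB'\otimes A')$. This means that $[Y]$ is killed by the map on $H^1$ induced by the wedge product
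$$\cD(V)\longrightarrow\Lambda^{a+1}\cD(B')\otimes\delta^{-1}.$$
If $B'=\check\chi(j)$, this map is an isomorphism, and $[Y]$ is trivial at $v$. Otherwise its kernel is $\cD_v^+(V)$. Its cokernel is crystalline with eigenvalues of odd weight, so has no $H^0$. Hence $[Y]$ vanishes in $H^1(\cD(V)/\cD_v^+(V))$.

In both cases $0\ne[Y]\in\Sel(V)$. This proves Thm.\ \ref{criterion}.\qed

\section{Vanishing of twisted Selmer groups}

\subsection{Statement}
In this section $k$ is a totally real field, and $S$ is a non-empty finite set of finite places with $\cO_{k,S}$ principal. Let $N_0\ge1$ and let $p\ge5$ be prime to $S$ and $N_0$. Let $E/\Q_p$ be finite, with residue field $\F_0$ and ramification index at most $(p-1)/2$.

We are given finitely many pairs $(W,\nu)$. Here $\nu\in\{1,2\}$, and $W$ is a representation of $\Gamma_k$ over $E$, unramified outside $Sp$, with absolutely irreducible reduction $\overline W$. For $i\in\Z$, a {\it small condition} for $W(i)$ is a family of $E$-subspaces $L_u\subset H^1(k_u,W(i))$, $u\mid p$, with
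\begin{equation}\label{small}
\sum_{u\mid p}\dim L_u\le\sum_{u\mid\infty}\dim H^0(k_u,W(i)).
\end{equation}

\begin{prop}\label{kill}
There is a character $\psi$ of $\Gamma_k$, of finite odd order divisible by $p$, unramified at $S$ and trivial at the places above $p$, with the following properties. Let $S'$ be the union of $S$ and the places where $\psi$ ramifies.
\begin{enumerate}
\item[(a)] $\psi_u^{N_0}\ne1$ for all $u\in S'$.
\item[(b)] For all $(W,\nu)$, all $i\in\Z$ and all small conditions $(L_u)$ for $W(i)$, a class in $H^1(k,W(i)\otimes\psi^{-\nu})$ which is unramified outside $S'p$ and lies in $L_u\otimes_E\Qp$ at each $u\mid p$ is zero.
\end{enumerate}
\end{prop}

\subsection{Proof of Prop.\ \ref{kill}}
We construct $\psi$ as a product $\psi_0\psi_1$.

\subsubsection*{Step 1: The prime-to-$p$ part.}
Let $k_1$ be the field cut out by $\mu_p$ and all the $\overline W$. Let $C$ be the number of triples consisting of a pair $(W,\nu)$, a class $i\bmod(p-1)$, and a family of $\F_0$-subspaces $\overline L_u\subset H^1(k_u,\overline W(i))$, $u\mid p$. Choose distinct odd primes $l,l'$, prime to $pN_0[k_1:k]$, such that
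$$l>C,\qquad l\equiv7\bmod8,\qquad \Big(\frac pl\Big)=1,\qquad \F:=\F_p(\mu_{ll'})\supset\F_0.$$
The last condition can be met by Zsigmondy's theorem. By Grunwald--Wang there is a character $\psi_0$ of order $ll'$, trivial above $p$, and unramified of order $ll'$ at each $u\in S$. It still has order $ll'$ on $\Gamma_{k_1}$. Let $k_2/k_1$ be the extension it cuts out. Let $S_1$ consist of $S$, the places above $p$, and the places where $\psi_0$ ramifies.

Consider the finitely many $\F[\Gamma_k]$-modules $M=\overline W(i)\otimes\psi_0^{-\nu}$ and their duals $M^*=\Hom_\F(M,\F(1))$. They have the following properties.
\begin{enumerate}
\item[(1)] The image of $\Gamma_k$ contains the scalars $\mu_{ll'}$. Hence $M$ and $M^*$ are simple $\F_p[\Gamma_k]$-modules with endomorphism field $\F$, and their ${\rm Gal}(k_2/k)$-cohomology vanishes.
\item[(2)] No $M$ is isomorphic, as an $\F_p[\Gamma_k]$-module, to any $M'^*$. For this would force $-\nu\equiv\nu'p^j\bmod l$, whereas $2$ and $p$ are squares modulo $l$ and $-1$ is not.
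\item[(3)] If $u\in S_1$ and $u\nmid p$, some element of $\Gamma_{k_u}$ acts by a non-trivial scalar. So $M$ and $M^*$ have no local cohomology at $u$.
\end{enumerate}

Let $(L_u)$ be a small condition and $T\subset W(i)$ a stable lattice. Let $\overline L_u$ be the reduction of the preimage of $L_u$ in $H^1(k_u,T)$. Then $\dim\overline L_u\le\dim L_u+\dim H^0(k_u,\overline W(i))$. Let $\mathcal H_M$ and $\mathcal H^*_M$ be the groups of classes in $H^1(k,M)$ and $H^1(k,M^*)$ which are unramified outside $S_1$. Let $\mathcal S\subset\mathcal H_M$ and $\mathcal S^*\subset\mathcal H_M^*$ be the subspaces defined by the $\overline L_u\otimes\F$ and by their annihilators. The Greenberg--Wiles formula and \eqref{small} give
$$\dim\mathcal S\le\dim\mathcal S^*.$$
There are at most $C$ such pairs $(\mathcal S,\mathcal S^*)$. An $\F_p[\Gamma_k]$-isomorphism between two of the modules is semilinear, and transports these pairs. So we may let $M$ run over representatives of the isomorphism classes.

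\subsubsection*{Step 2: Bilinear forms from commutators.}
By (1) and (2), evaluation of cocycles gives a surjection
$$\Gamma_{k_2}\longrightarrow\prod_M\Hom_\F(\mathcal H_M,M)\times\Hom_\F(\mathcal H_M^*,M^*).$$
Indeed, the image is a submodule of a semisimple module, and a non-zero map to a simple module which kills it would be a non-zero class with trivial restriction to $k_2$.

Fix an isomorphism $\F(1)\cong\F$. To $g_1,g_2\in\Gamma_{k_2}$ we attach the bilinear forms
$$(s,s^*)\longmapsto\<s(g_1),s^*(g_2)\>-\<s(g_2),s^*(g_1)\>$$
on the spaces $\mathcal H_M\times\mathcal H_M^*$. To a product $\kappa$ of commutators $[g_1,g_2]$ we attach the sum $b_\kappa$ of these forms. By the surjectivity, one commutator can produce any form of rank one for a single $M$, and zero for the others. So every family of bilinear forms is of the shape $b_\kappa$.

For each pair $(\mathcal S,\mathcal S^*)$ choose a minor of size $\dim\mathcal S$ of the restriction of a variable form to $\mathcal S\times\mathcal S^*$. It is a non-zero polynomial of degree at most one in each matrix entry. Since $|\F|>C$, these polynomials have a common non-zero value. We may thus fix $\kappa$ such that
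\begin{equation}\label{nondeg}
b_\kappa\text{ has trivial left kernel on every }\mathcal S\times\mathcal S^*.
\end{equation}

Let $s$, $s^*$ be cocycles with classes in $\mathcal S$, $\mathcal S^*$. Their cup product is locally trivial. As $\cO_{k,S_1}$ is principal, $s\cup s^*=dz$ for a cochain $z$ unramified outside $S_1$. We fix $z$ for each of the finitely many pairs $(s,s^*)$. The equation $dz=s\cup s^*$ gives $z(\kappa)=-b_\kappa(s,s^*)$. Since $s$ and $s^*$ vanish on $\kappa$, it also gives, for $g\in\Gamma_{k_1}$,
\begin{equation}\label{shift}
s(g\kappa)=s(g),\qquad s^*(g\kappa)=s^*(g),\qquad z(g\kappa)=z(g)-b_\kappa(s,s^*).
\end{equation}

\subsubsection*{Step 3: The $p$-part.}
Let $k_3$ be obtained from $k_1$ by adjoining the $p$-th roots of $\cO_{k,S_1}^\times$. As $k_3/k_1$ is an abelian $p$-extension, $\kappa$ fixes $k_3$, and there is $g\in\Gamma_{k_3}$ with $\psi_0(g)\ne1$. Choose distinct places $q,q'\notin S_1$ with Frobenius elements $g$ and $g\kappa$ in a finite Galois extension containing $k_2k_3$, through which all the cochains above factor. Frobenius acts by a non-trivial scalar, so $M$ and $M^*$ have no local cohomology at $q$ or $q'$.

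Since $q$ splits in $k_3$, class field theory gives a homomorphism $\lambda_q:\Gamma_k\to\F_p$, ramified exactly at $q$ and trivial at all places of $S_1$. We scale it so that ${\rm inv}_q(\lambda_q\cup x)=x(\Frob_q)$ for unramified $x\in H^1(k_q,\F(1))$. We define $\lambda_{q'}$ in the same way. With $\zeta$ a primitive $p$-th root of unity, put
$$\lambda=\lambda_{q'}-\lambda_q,\qquad\psi_1=\zeta^\lambda,\qquad\psi=\psi_0\psi_1.$$
All assertions except (b) are now clear.

\subsubsection*{Step 4: Proof of {\rm(b)}.}
Suppose there is a non-zero class as in (b). Let $\cO'$ be the ring of integers of $E(\mu_{ll'p})$, with uniformizer $\varpi$ and residue field $\F'$. We extend $s^*$, $z$ and $b_\kappa$ linearly to $\F'$. We may scale the class so that it is integral with non-zero reduction modulo $\varpi$.

Let $(\zeta-1)=(\varpi^d)$. By the bound on the ramification of $E$, the ring $\cO'/(\zeta-1)^2=\F'[\varpi]/(\varpi^{2d})$ is an $\F_0$-algebra. In it, $\psi_1^{-\nu}=1-\nu(\zeta-1)\lambda$. Reduce a cocycle to this ring, and take its coefficients of $1$ and of $\varpi^d$. After rescaling the latter, we obtain cochains $s,s_1$ with values in $M\otimes\F'$ such that
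$$ds=0,\qquad ds_1=-\lambda\cup s.$$
At $u\mid p$, where $\lambda=0$, both have classes in $\overline L_u\otimes\F'$. The class of $s$ is non-zero and trivial at $q$ and $q'$, so it lies in $\mathcal S\otimes\F'$.

Let $s^*\in\mathcal S^*$. Then $y=s_1\cup s^*-\lambda\cup z$ is a $2$-cocycle with values in $\F'(1)$. Its local invariants vanish outside $q$ and $q'$: above $p$ by orthogonality, at the rest of $S_1$ by (3), and elsewhere because it is unramified. At $q$ we have $s^*=dx$, with $x=(g-1)^{-1}s^*(g)$. There $y$ is cohomologous to $-\lambda\cup(z+s\cup x)$, and $z+s\cup x$ is an unramified cocycle. Hence
$${\rm inv}_q(y)=z(g)+\<s(g),gx\>.$$
At $q'$ we get the negative of the same expression with $g$ replaced by $g\kappa$. By \eqref{shift} the sum of all invariants is $b_\kappa(s,s^*)$. It vanishes by global reciprocity, for every $s^*\in\mathcal S^*$. This contradicts \eqref{nondeg}.\qed

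\section{The choice of the prime}

\subsection{Irreducibility at split primes}

\begin{prop}\label{irred}
Let $\rho_1,\dots,\rho_J$ be the compatible systems attached to regular algebraic polarized cuspidal representations over CM-fields, and let $L$ be a number field. There is a set of primes $p$ of positive density, all totally split in $L$, such that for a suitable $\iota:\Qp\cong\C$ the corresponding members of $\rho_1,\dots,\rho_J$ are irreducible.
\end{prop}

The use of complex conjugation and of a single polarized constituent in the proof follows \cite{Xia,FW}.

\begin{proof}
By \cite{PT} and a reduction of Xia \cite{Xia}, cf.\ \cite[\S1.2]{FW}, we may assume that each system is Lie-irreducible above a set of primes of positive density.

Let $\rho$ be one of the systems, with members defined over the completions of a number field $M\subset\overline\Q$. Let $\mathbf G_\ell$ be the connected monodromy group, over $\Q_\ell$, of $\bigoplus_{\lambda\mid\ell}\rho_\lambda$. We use the following results of Serre and Larsen--Pink, \cite{Ser}, \cite[\S\S6--9]{LP}. The field $F^\circ$ over which monodromy becomes connected does not depend on $\ell$. For a set of places $v$ of $F^\circ$ of density one, Frobenius generates a maximal torus $T_v$, whose character group is generated by the Frobenius eigenvalues. The conjugacy class of $T_v$ in finitely many of the $\mathbf G_\ell$ can be prescribed. After enlarging $L$, which we take to be Galois and to contain $M$, the group $\mathbf G_\ell$ is unramified and split over $L\Q_\ell$ for a set of $\ell$ of density one. All primes below are taken in these sets.

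Call an element of a Weyl group {\it special} if its component in each simple factor is $-1$ when that factor contains $-1$, and is a Coxeter element otherwise.

{\bf A.} Choose distinct large primes $\ell_j$, unramified in $L$, with $\rho_j$ Lie-irreducible above $\ell_j$. The special elements form a conjugacy class stable under diagram automorphisms and under powers prime to their order. So there is a tame cocycle with values in the Weyl group of $\mathbf G_{\ell_j}$ which sends a generator of inertia to a special element. As the group is quasi-split, the cocycle comes from a maximal torus, \cite{Rag}. For each $\rho_j$ choose a place $v_j$ such that $T_{v_j}$ is of this type at $\ell_j$ and unramified at the other $\ell_i$. Let $\sigma\in\Gamma_\Q$ be the product of generators of tame inertia at $\ell_1,\dots,\ell_J$. It fixes $L$, and acts on the characters of each $T_{v_j}$ by a special element of the Weyl group at $\ell_j$.

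Let $p$ be a prime, with a place of $\overline\Q$ above it, whose Frobenius agrees with $\sigma$ on $L$ and on the splitting fields of the $T_{v_j}$. These primes have positive density. As $\mathbf G_p$ is split, $\sigma$ also acts through the Weyl group at $p$.

We drop the index $j$. Let $\lambda_0\mid\ell$ and $\lambda\mid p$ be the places of $M$ used above, and $G$, $G'$ the connected monodromy groups of $\rho_{\lambda_0}$, $\rho_\lambda$. The Frobenius eigenvalues identify the weights of these two representations. By regularity they have multiplicity one. Subtracting their barycenter, we obtain a set $\Omega$ spanning a real vector space $X$. We give $X$ the Euclidean structure dual to $\sum_{x\in\Omega}x^2$. The group $G$ acts irreducibly, and the Weyl group $W'$ of $G'$ contains a special element of the Weyl group $W$ of $G$.

{\bf B.} {\it Two points of $\Omega$ at maximal distance are conjugate under $W'$.} Write $X=X_0\oplus\bigoplus_{i\geq 1} X_i$. Here $X_0$ belongs to the simple factors of $G$ whose Weyl group contains $-1$, and the $X_i$ belong to the others. These have type $A_d$ $(d\ge2)$, $D_d$ ($d$ odd) or $E_6$. Accordingly $\Omega=\prod_i\Omega_i$.

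The difference between a vertex of the convex hull of $\Omega$ and the next weight along an edge is a root of $G$. The roots obtained in this way form a root system stable under $W'$, and it contains all roots of the simply laced factors. A reflection cannot move an irreducible component of rank at least two. Hence $W'=\prod_i W_i'$, with $W_i'$ a reflection group on $X_i$. Here $-1\in W_0'$, and $W'_i$ contains a Coxeter element $w_i$ of the factor $W_i$ for $i\ge1$.

Suppose that $W_i'\subset W_i$. Since $1-w_i$ maps the weight lattice onto the root lattice, the roots of $W_i'$ generate the latter, and $W'_i=W_i$. If $W_i'\not\subset W_i$, then $W'_i$ contains an outer reflection, $\Omega_i=-\Omega_i$, and the type is $A_2$ or $D_d$ with $d\ge3$. The first case is impossible, as a non-trivial self-dual irreducible representation of ${\rm SL}_3$ has a multiple zero weight. In the second case, a reflection subgroup of $W(B_d)$ containing $w_i$ and a sign change is $W(B_d)$ or $W(B_{d-1})\times W(B_1)$.

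So each factor of $W'$ either contains $-1$ or is transitive on the vertices of $\Omega_i$. Two points at maximal distance are vertices at maximal distance in each factor, and the claim follows.

{\bf C.} {\it Some constituent of $\rho_\lambda$ which contains a vertex is polarized.} For any member of the system, a complex conjugation $c$ acts on the connected monodromy group of the induction of $\rho$ to the totally real subfield. Modify this action by an inner automorphism so that it preserves a Borel pair, with torus $T$, and call the result $\vartheta$. By the polarization, $-\vartheta$ preserves $\Omega$, and it permutes the constituents as conjugate duality does.

Every semisimple element in the component of $c$ is conjugate into one coset of $(T^\vartheta)^\circ$. So, for $N$ sufficiently divisible, the characteristic polynomials of the $\rho(g^{2N})$, $g\in c\Gamma_{F^\circ}$, are Zariski dense in those of $(T^\vartheta)^\circ$. (We take $F^\circ$ Galois over the totally real subfield.) By Chebotarev's theorem, the formal character of $(T^\vartheta)^\circ$ on $\rho$ is the same for all members of the system. Hence so is the number
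$$\max_{x\in\Omega}|x+\vartheta x|,$$
which is twice the maximal length of a restricted weight. For $\lambda_0$, the map $-\vartheta$ sends the highest weight to the lowest one, so this number is the diameter of $\Omega$. Thus for $\lambda$ there is a vertex $x$ at maximal distance from $-\vartheta x$. By B, the irreducible constituent $B$ of $\rho_\lambda$ which contains $x$ also contains $-\vartheta x$. So the polarization of $\rho_\lambda$ restricts to a polarization of $B$, which is again totally odd.

{\bf D.} After removing a set of primes $p$ of density zero, $B$ is Fontaine--Laffaille and its reduction stays irreducible after adjoining $\mu_p$, \cite[Prop.\ 5.3.2]{BLGGT}. By \cite[Thm.\ 5.5.1]{BLGGT}, $B$ belongs to a compatible system. The member $B_{\lambda_0}$ has characteristic polynomials dividing those of $\rho_{\lambda_0}$. So it is a representation of the monodromy group of $\rho_{\lambda_0}$, whose weights lie in $\Omega$ and include a vertex. It therefore contains the irreducible representation of $G$ with that extremal weight. Hence $\dim B=\dim\rho$.
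\end{proof}

\subsection{Existence of good refinements}

\begin{lem}\label{goodref}
Let $\tau$ be an isobaric sum of conjugate self-dual cuspidal representations with exponents $\pm\frac12,\dots,\pm(m-\frac12)$. There is a number field $L\supset F$ such that, for all $p$ totally split in $L$ outside a set of density zero, and all $\iota$, $\tau$ has a good refinement. For each $v\mid p$, $D_v^+$ is the sum of the negative weight spaces of a cocharacter of the monodromy group which is conjugate to the Hodge cocharacter.
\end{lem}
\begin{proof}
Take $L$ Galois over $\Q$ and such that $\rho_\tau|_{\Gamma_L}$ has connected monodromy group $G$. The number of distinct weights of $G$ on $\Lambda^m\rho_\tau$ is the same for all members of the compatible system. Apply Chebotarev's theorem to one member. It shows that, outside a set of $p$ of density zero, Frobenius at each $v\mid p$ has this many distinct eigenvalues on $\Lambda^m$.

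Now take the $p$-adic member, and identify $\Dc$ with the standard fiber functor over $\Qp$. Then $\varphi\in G(\Qp)$ separates the weights of $\Lambda^m$. So it is regular semisimple, and lies in a maximal torus $T$. The Hodge filtration is defined by a cocharacter $\mu$ of $G$. The big cells around the $T$-fixed points cover a flag variety. So some conjugate $\mu'$ of $\mu$, with values in $T$, defines the opposite filtration. Let $D_v^+$ be the sum of the negative weight spaces of $\mu'$. It is $\varphi$-stable and complementary to $\Fil^0$. The line $\Lambda^mD_v^+$ is the whole lowest $\mu'$-weight space, so its $T$-weight has multiplicity one. This gives (i) and (ii) of Def.\ \ref{refinement}. We make this choice at one place of each pair $\{v,\bar v\}$ and define $D^+_{\bar v}$ by (iii). By duality it has the same properties.
\end{proof}

\section{Proof of the main theorem}

\subsection{Completing to an isobaric sum}
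Put $k=F^+$. We make the following construction for each $\Pi=\Pi_j=\Pi_0\otimes\chi_0$. Choose $m$ larger than all the $|a_i|$. There are conjugate self-dual Hecke characters with any prescribed exponents in $\frac12+\Z$. So we can choose $\mu_1,\dots,\mu_{2m-n}$ such that
$$\tau=\Pi_0\boxplus\mu_1\boxplus\dots\boxplus\mu_{2m-n}$$
has exponents $\pm\frac12,\dots,\pm(m-\frac12)$ at every archimedean place.

Let $\mathcal K$ be an imaginary quadratic field, ramified at a prime where $F$ and all the $\tau$ are unramified. Put $F'=F\mathcal K$ and let $\tau'$ be the base change of $\tau$ to $F'$. Its summands remain cuspidal, and $F'^+$ is a quadratic extension of $k$.

\begin{lem}\label{descent}
The pair $(F',\tau')$ satisfies Hyp.\ \ref{standing}.(a).
\end{lem}
\begin{proof}
The summands of $\tau'^\vee$ are distinct, and conjugate symplectic in view of their exponents. They form a discrete generic parameter of $H_m$ over $F'^+$. Normalize the local packets by a Whittaker datum coming from $k$. Choose the generic member at each finite place, and the holomorphic discrete series of weight $m$ at each real place. The real places of $F'^+$ come in pairs above those of $k$, and the two places of a pair give the same quadratic character of the component group. So the product of all local characters is trivial. By \cite[Thm.\ 2.5.2]{Mok} the representation occurs in the discrete spectrum. It is cuspidal because it is tempered.
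\end{proof}

\subsection{Proof of Thm.\ \ref{main}}
Enlarge $S$ so that it is non-empty, $\cO_{k,S}$ and $\cO_{F',S}$ are principal, and $F'/\Q$ and all the $\tau$ and $\chi_0$ are unramified outside $S$. The descents of Lem.\ \ref{descent} are then unramified outside $S$. Let $N_0$ be $8$ times the product of the orders of the $\chi_0$.

By Prop.\ \ref{irred}, Lem.\ \ref{goodref} and \cite[Prop.\ 5.3.2]{BLGGT}, we can choose an arbitrarily large prime $p$, and $\iota$, with the following properties. The prime $p$ splits totally in $F'$ and in the fields cut out by the $\chi_0$. Each $\rho_{\Pi_0}$ has absolutely irreducible reduction. Each $\tau$ has a good refinement as in Lem.\ \ref{goodref}. We give $\tau'$ the induced refinement. The constituents $B$ of $\rho_\tau$ are $\rho_{\Pi_0}$ and the $\rho_{\mu_i}$, and they remain irreducible over $F'$. Since each is conjugate self-dual,
\begin{equation}\label{half}
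\dim D_v^+(B)+\dim D_{\bar v}^+(B)=\dim B.
\end{equation}

Let $\psi$ be a character of $k$ of finite order, trivial above $p$, and put
$$\chi=\big(\chi_0\cdot(\psi\circ N_{F/k})\big)\circ N_{F'/F}.$$
We use Shapiro's lemma to write the Selmer groups of \eqref{Vs}, for $(F',\tau',\chi)$, as sums of Selmer groups over $k$. There are three cases.

{\it First case: $V=\chi^{-1}\check\chi(i)$.} The induction to $k$ is a sum of four characters $W(i)\otimes\psi^{-2}$, with $W$ independent of $\psi$ and $i$. The local conditions are zero, hence small.

{\it Second case: $V=B\otimes\check\chi(i)$, and $W={\rm Ind}_F^k(B\otimes\check\chi_0)$ is irreducible.} Then $B\otimes\check\chi_0$ and its conjugate have different Frobenius traces at some place. These remain different modulo $p$ when $p$ is large, so $\overline W$ is absolutely irreducible. The induction of $V$ is the sum of $W(i)\otimes\psi^{-1}$ and its twist by the character of $\mathcal K$, and the local conditions split accordingly. By \eqref{locdim} and \eqref{half} they have dimension at most $\frac12\dim W$ at each $u\mid p$. Complex conjugations have trace zero on $W$, so the conditions are small.

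{\it Third case: $V=B\otimes\check\chi(i)$, and $B\otimes\check\chi_0$ extends to a representation $W$ of $\Gamma_k$.} The Hodge numbers show that $B=\rho_{\Pi_0}$ and that $n$ is even. By quadratic descent, $W$ is attached to a regular algebraic cuspidal representation of $\GL_n(\A_k)$. So complex conjugations have trace zero on $W$, by \cite{CLH}. The induction of $V$ is the sum of the twists of $W(i)\otimes\psi^{-1}$ by the four characters of ${\rm Gal}(F'/k)$. The local conditions split accordingly, provided $D_v^+(B)$ and $D_{\bar v}^+(B)$ define the same subspace of $\Dc(W)$. By Def.\ \ref{refinement}.(iii), this means that $D_v^+(B)$ is Lagrangian for the pairing on $B$ obtained from $B^c\cong B^\vee(1)$ and the extension $W$. The monodromy group preserves this pairing up to scalars, and the multiplier has weight $-1$ under the Hodge cocharacter. So negative weight spaces are isotropic, and $D_v^+(B)$ is Lagrangian by Lem.\ \ref{goodref}. Again the conditions have dimension at most $\frac12\dim W$ and are small.

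We have found a finite list of pairs $(W,\nu)$, independent of $\psi$ and $i$. The $W$ and the refinements are defined over an extension $E/\Q_p$ whose degree is bounded independently of $p$. So for large $p$ we may apply Prop.\ \ref{kill}, simultaneously for all $\Pi_j$. Let $\psi$ be the character it provides.

By Prop.\ \ref{kill}.(a) and the choice of $N_0$, the restriction $\omega$ of $\chi$ to $F'^+$ satisfies $\omega_u^2\ne1$ at all places above $S'$. Thus Hyp.\ \ref{standing} holds for $F'$, $\tau'$, $\chi$ and these places. By Prop.\ \ref{kill}.(b), all the Selmer groups of \eqref{Vs} vanish. Thm.\ \ref{criterion} gives
$$L(\tfrac12,\tau'\otimes\chi)\ne0.$$
But $L(s,\tau'\otimes\chi)$ is the product of $L(s,\Pi\otimes(\psi\circ N_{F/k}))$ and entire functions. This proves the non-vanishing. The order of $\psi$ is divisible by $p$, which can be taken arbitrarily large, so there are infinitely many such $\psi$.\qed

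\subsection{Proof of the corollaries}
For Cor.\ \ref{corGHL}, choose a conjugate self-dual Hecke character $\chi_1$ with infinity type $\alpha_\infty$. Choose a character $\chi_0$ of finite order such that $\chi_0\chi_1$ restricts to the given $\alpha_v$. Then $(\Pi\otimes\chi_1)\otimes\chi_0$ satisfies Hyp.\ \ref{H}. Apply Thm.\ \ref{main}, with $S$ containing the places below the given $v$, and put $\chi=\chi_0\chi_1\cdot(\psi\circ N_{F/F^+})$.

For Cor.\ \ref{corTR}, write $\pi_j^\vee\cong\pi_j\otimes\xi_j$. The character $\xi_j$ has finite order, and it has the same sign at all real places by \cite{Pat}. Choose a CM-field $F$ with $F^+=k$ over which all the $\pi_j$ remain cuspidal. By \cite[Lem.\ A.2.5]{BLGGT}, $\xi_j\circ N_{F/k}=\chi_j\chi_j^c$ for a character $\chi_j$ of finite order. Then $\pi_{j,F}\otimes\chi_j$ is conjugate self-dual, so the base change $\pi_{j,F}$ satisfies Hyp.\ \ref{H}. The assertion follows from Thm.\ \ref{main} and the factorization
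$$L(s,\pi_{j,F}\otimes(\psi\circ N_{F/k}))=L(s,\pi_j\otimes\psi)\,L(s,\pi_j\otimes\psi\varepsilon_{F/k}).\qed$$

\end{document}
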